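# Flat dimension of Frobenius–Witt cotangent complex

Claude

*Autonomous unpublished manuscript*

**Abstract**

Mao proved that a $p$-local Noetherian ring is regular exactly when its Frobenius–Witt cotangent complex is flat, and that this complex is flat for valuation rings.

We show that the criterion persists when the cotangent complex is truncated, even down to Kähler differentials, and we extend it to all flat dimensions. The only values are $0$, $1$ and $\infty$, and they distinguish regular rings, singular local complete intersections, and all other rings. The argument also proves Vasconcelos' conjecture on Kähler differentials of finite projective dimension.

In a second direction, we prove flatness for coherent domains of char $p$ and weak dimension at most two whose fraction field has finite $p$-degree. We show that neither finite weak dimension nor flatness of Frobenius suffices on its own.

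## 1 Introduction

Fix a prime $p$. For a ring $R$, put $\overline R:=R\otimes^{\mathbb L}_{\mathbb Z}\mathbb F_p$. Let $\psi_R:R\to\overline R$ be reduction followed by Frobenius, and let $\psi^*$ denote derived base change along $\psi_R$. The Frobenius–Witt cotangent complex $FL_R$ of Shimada [Shi26] is a derived form of Saito's module $F\Omega_R$ [Sai22]. By [Mao26, Thm 1.2], it is the fiber of a natural map

$$\partial_R:\psi^*L_{R/\mathbb Z}\longrightarrow\overline R[1].$$

Suppose that $R$ is Noetherian and *$p$-local*, i.e. $p$ lies in its Jacobson radical. Mao's criterion [Mao26, Thm 1.5] says that $R$ is regular if and only if $FL_R$ is flat. Earlier criteria [Sai22, HJ24, Tak26] use only a module of differentials, but they prescribe its rank and impose finiteness conditions. Ishizuka and Shimada [IS26], who compare Mao's criterion with a prismatic one, attribute the absence of a rank condition to the higher homotopy groups.

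Our first result is that almost all of the higher homotopy of the cotangent complex can be discarded. A *truncation* of $FL_R$ is obtained by killing a 1-connective part of the cotangent complex whose $\pi_1$ vanishes generically (Definition 3.2). The complex $FL_R$ itself is an example.

**Theorem 1.1. (Theorem 3.5)** *Let $R$ be a $p$-local Noetherian ring. If some truncation of $FL_R$ has finite flat dimension, then $R$ is a local complete intersection. If some truncation is flat, then $R$ is regular.*

In the extreme case, the cotangent complex is replaced by the module of Kähler differentials. This gives a complex $F\Omega^{\mathbb L}_R$ (Construction 3.4), equal to $\psi^*\Omega_{R/\mathbb F_p}$ in char $p$ and to $\operatorname{fib}(\psi^*\Omega_{R/\mathbb Z}\to\overline R[1])$ in mixed characteristic.

**Theorem 1.2. (Corollary 3.6)** *Let $R$ be a $p$-local Noetherian ring which is either a reduced $\mathbb F_p$-algebra, or normal and $p$-torsion-free. Then the flat dimension of $F\Omega^{\mathbb L}_R$ is*

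- *$0$ if $R$ is regular;*
- *$1$ if $R$ is a local complete intersection which is not regular;*
- *$\infty$ otherwise.*

*For $FL_R$, the same holds for every $p$-local Noetherian ring.*

Neither $F$-finiteness nor excellence is assumed. The assertion about $FL_R$ can also be deduced from Mao's criterion and Avramov's theorem [Avr99]. The assertion about $F\Omega_R^{\mathbb L}$ requires the following, in a form valid over any regular base and without finite type hypotheses (Theorem 2.4).

**Theorem 1.3. (Corollary 2.5)** *Let $R$ be a local ring essentially of finite type over a perfect field $\kappa$. If $\kappa$ has positive characteristic, assume that $R$ is generically reduced. If $\Omega_{R/\kappa}$ has finite projective dimension, then $R$ is a reduced complete intersection.*

In characteristic zero, this was conjectured by Vasconcelos [Vas78]. The case of projective dimension at most one goes back to Ferrand and Vasconcelos [Fer67, Vas67]. Avramov and Herzog [AH94] treated graded algebras in characteristic zero, and Briggs [Bri22] deduced the conjecture from the Eisenbud–Mazur conjecture. We are not aware of an earlier unconditional proof.

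The idea of mapping the conormal module or the cotangent complex to an object of finite flat dimension is due to Briggs [Bri22] and Briggs–Iyengar [BI23], and the latter paper uses Atiyah classes. Our Proposition 2.2 is close to what one gets by combining [Bri22] with the bound on support varieties of Briggs–Grifo–Pollitz [BGP24]. We prove it directly, and then run the induction of [Vas67].

For non-Noetherian rings, Mao proves flatness of $FL_V$ for valuation rings $V$ [Mao26, Thm 1.6], building on Gabber–Ramero [GR03]. These are the local rings of weak global dimension at most one. We treat the next dimension.

**Theorem 1.4. (Theorem 4.5 and Corollary 4.6)** *Let $R$ be a coherent domain of char $p$ and weak global dimension $\le2$, whose fraction field $K$ satisfies $[K:K^p]<\infty$. Then $L_{R/\mathbb F_p}$ and $FL_R$ are flat. So is $FL_S$ whenever $R=S/\varpi$ for a nonzerodivisor $\varpi\in S$ which is nilpotent modulo $p$.*

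The Frobenius of $R$ need not be finite. Nor need $R$ be finitely presented over a valuation ring, which is the setting of [Lyu26].

**Warning 1.5.** Two natural strengthenings are false. Theorem 1.2 fails for Saito's module $F\Omega_R=\pi_0(F\Omega_R^{\mathbb L})$ (Example 3.7), and Theorem 1.4 fails without coherence (Example 4.8). We do not know whether $FL_R$ is flat for every coherent ring of finite weak global dimension. Also, Theorem 1.4 does not contain the mixed characteristic case of Mao's theorem on valuation rings.

We use homological degrees. The *flat dimension* of a connective module is the least $n\ge0$ such that it has Tor-amplitude $\le n$. A Noetherian ring is a *local complete intersection* (lci) if all its local rings are complete intersections. Besides the flatness of $FL_R$ for regular $R$, we take from [Mao26, Cons 3.24, Lem 3.4] the natural transitivity sequence

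$$FL_R\otimes^{\mathbb L}_{\overline R}\overline S\longrightarrow FL_S\longrightarrow\psi^*L_{S/R}\tag{1.1}$$

of a map $R\to S$, and the values $FL_{\mathbb Z}=\mathbb F_p$ and $FL_{\mathbb F_p}=0$.

## 2 Quotients of cotangent complex of finite flat dimension

In this section, we bound the number of relations of a local ring that a complex of finite flat dimension can detect (Proposition 2.3), and we apply the bound to Kähler differentials (Theorem 2.4). There is no restriction on the characteristic, and all tensor products are derived.

**Construction 2.1. (Atiyah class, [Ill71, IV.2.3])** Let $Q\to R$ be a map of rings. Tensoring with the principal parts sequence $L_{R/Q}\to P^1_{R/Q}\to R$ of $R$-bimodules gives a map

$$\mathrm{at}_M:M\longrightarrow M\otimes_RL_{R/Q}[1],$$

natural in $M\in D(R)$ and compatible with shifts. The sequence is functorial in $R$. Hence, for $Q\to E\to R$ and $X\in D(E)$, the map $\mathrm{at}_{X\otimes_ER}$ is $\mathrm{at}_X\otimes_ER$ followed by the map induced by $L_{E/Q}\otimes_ER\to L_{R/Q}$.

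If $E=Q/f$ for a nonzerodivisor $f$, then $L_{E/Q}\simeq E[1]$, with generator $f$, and $P^1_{E/Q}\simeq E\otimes_QE$. In this case we have a fiber sequence

$$E\otimes_QX\longrightarrow X\xrightarrow{\ \mathrm{at}_X\ }X[2].\tag{2.1}$$

In the next two propositions, $Q\to R=Q/I$ is a surjection of Noetherian local rings with $\operatorname{pd}_QR<\infty$. We write $\mathfrak m$ for the maximal ideal of $R$ and $k$ for its residue field. We fix a map

$$u:L_{R/Q}\longrightarrow Y$$

in $D(R)$, where $Y$ is connective and $Y\otimes_Rk$ is bounded. It induces a $k$-linear map $\bar u:I/\mathfrak m_QI\to\pi_1(Y\otimes_Rk)$.

**Proposition 2.2.** *Let $f\in I$ be a nonzerodivisor of $Q$ with $\bar u(f)\ne0$. Then $\operatorname{pd}_{Q/f}R<\infty$.*

**Proof.** Put $E:=Q/f$, $D:=k\otimes_ER$, $N:=Y[-1]$ and $c:=\operatorname{pd}_QR$. We must show that $D$ is bounded. The element $f$ defines a map $s:R\to N$ with $s\otimes_Rk\neq0$.

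The Atiyah class followed by $u$ is a natural map $\alpha_M:M\to M\otimes N[2]$. Define its iterates

$$\alpha_M^n:M\longrightarrow M\otimes N^{\otimes n}[2n],\qquad\alpha_M^{n+1}:=(\alpha_M\otimes\mathrm{id})\circ\alpha^n_M.$$

Since $N[2]$ is 1-connective, every perfect complex $P$ satisfies $\alpha_P^n=0$ for $n\gg0$.

Base change of (2.1), for $X=k$, gives a map $\chi:D\to D[2]$ with fiber $R\otimes_Qk$. Thus $\chi:\pi_{i+2}D\to\pi_iD$ is bijective for $i\ge c$. By Construction 2.1 we have $\alpha_D=\chi\otimes s$, and therefore $\alpha_D^n=\chi^n\otimes s^{\otimes n}$. Set

$$\widehat D:=\lim\big(\cdots\xrightarrow{\chi}D[-4]\xrightarrow{\chi}D[-2]\xrightarrow{\chi}D\big),$$

with projections $\rho_m:\widehat D\to D[-2m]$. The towers of homotopy groups are eventually constant, and $\rho_m$ is an isomorphism on $\pi_j$ for $j\ge c-2m$. In particular $\mathfrak m$ kills $\pi_*\widehat D$, and it suffices to prove that $\widehat D=0$.

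The fiber $G_m$ of $\rho_m$ lies in degrees $<c-2m$, and its homotopy groups are killed by $\mathfrak m^2$. It is the colimit of its truncations $\tau_{\ge-j}G_m$, each a finite extension of shifted $k$-vector spaces. So, if $N\otimes k$ lies in degrees $\le b$, then

$$G_m\otimes N^{\otimes n}\text{ lies in degrees }<c-2m+nb.\tag{2.2}$$

Let $g:P\to\widehat D$ be a map from a perfect complex, and choose $n$ with $\alpha_P^n=0$. For every $m$, naturality gives

$$(\rho_mg)\otimes s^{\otimes n}=\alpha^n_{D[-2m-2n]}\circ\rho_{m+n}g=(\rho_{m+n}g\otimes\mathrm{id})\circ\alpha_P^n=0.$$

Hence $g\otimes s^{\otimes n}:P\to\widehat D\otimes N^{\otimes n}$ factors through $G_m\otimes N^{\otimes n}$ for every $m$. Taking $m$ large in (2.2), we find that $g\otimes s^{\otimes n}=0$. The map $s\otimes k$ is split injective, so $g\otimes k=0$.

Since $\widehat D$ is a filtered colimit of perfect complexes, it follows that $\widehat D\otimes k=0$. The Koszul complex on generators of $\mathfrak m$ is a finite extension of shifts of $k$, so its tensor product with $\widehat D$ vanishes too. But a nonzero complex with $\mathfrak m$-power torsion homotopy groups remains such after taking the cofiber of an element of $\mathfrak m$. Thus $\widehat D=0$. □

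**Proposition 2.3.** *The rank $r$ of $\bar u$ is at most $\operatorname{grade}I$. If equality holds, then $I$ is generated by a regular sequence, and $\bar u$ is injective.*

**Proof.** By a theorem of Auslander–Buchsbaum, a nonzero ideal of finite projective dimension in a Noetherian local ring contains a nonzerodivisor [BH93, Cor 1.4.7]. This settles the case $r=0$.

Suppose that $r>0$. Then $I\ne0$, so $I$ lies in no associated prime of $Q$. The elements of $I$ killed by $\bar u$ form a strictly smaller ideal. Prime avoidance gives a nonzerodivisor $f\in I$ with $\bar u(f)\ne0$. By Proposition 2.2, the ring $R$ has finite projective dimension over $E:=Q/f$.

The map $u$ induces

$$u':L_{R/E}=\operatorname{cofib}\big(R[1]\xrightarrow{f}L_{R/Q}\big)\longrightarrow Y':=\operatorname{cofib}(R[1]\to Y).$$

Here $Y'$ is connective, $Y'\otimes k$ is bounded, and $\pi_1(Y'\otimes k)=\pi_1(Y\otimes k)/k\bar u(f)$. So $\bar u'$ has rank $r-1$, while $\operatorname{grade}(I/f)=\operatorname{grade}I-1$. By induction, $r\le\operatorname{grade}I$, and in the case of equality $I$ is generated by a regular sequence of length $r$. In that case $I/\mathfrak m_QI$ has dimension $r$, so $\bar u$ is injective. □

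Now let $\Lambda$ be a regular ring, and $(R,\mathfrak m,k)$ a Noetherian local $\Lambda$-algebra. By the existence of Cohen factorizations [AFH94, Thm 1.1], we may write $\widehat R=Q/I$ for a regular local $\Lambda$-algebra $Q$.

**Theorem 2.4.** *Let $Z\to L_{R/\Lambda}\to X$ be a fiber sequence in $D(R)$. Suppose that*

- *$Z$ is 1-connective, and $\pi_1(Z)_{\mathfrak p}=0$ for some prime $\mathfrak p$ of $R$;*
- *$X\otimes_Rk$ is bounded.*

*Then $R$ is a complete intersection, and the map $\pi_1(Z\otimes_Rk)\to\pi_1(L_{\widehat R/Q}\otimes_{\widehat R}k)$ is zero.*

**Proof.** Let $u:L_{\widehat R/Q}\to Y$ be the cofiber of $Z\otimes_R\widehat R\to L_{\widehat R/Q}$. We have $L_{\widehat R/R}\otimes k=0$ by flat base change, so transitivity gives a fiber sequence

$$L_{Q/\Lambda}\otimes_Qk\longrightarrow X\otimes_Rk\longrightarrow Y\otimes_{\widehat R}k.$$

The first term is the fiber of $L_{k/\Lambda}\to L_{k/Q}$, and is bounded because $\Lambda$ and $Q$ are regular. Hence $Y\otimes k$ is bounded.

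The complex $Y$ is 1-connective, and $\pi_1Y$ is the cokernel of $\pi_1(Z)\otimes_R\widehat R\to I/I^2$. Thus the rank $r$ of $\bar u$ is the minimal number of generators of $\pi_1Y$. Choose a prime $\mathfrak P$ of $\widehat R$ over $\mathfrak p$. Then $(\pi_1Y)_{\mathfrak P}=(I/I^2)_{\mathfrak P}$. By Nakayama's lemma and Krull's height theorem, this module needs at least $\operatorname{ht}I=\operatorname{grade}I$ generators. So $r\ge\operatorname{grade}I$.

By Proposition 2.3, the ideal $I$ is generated by a regular sequence and $\bar u$ is injective. These are the two assertions. □

**Corollary 2.5.** *Let $R$ be as in Theorem 1.3, with $\operatorname{pd}_R\Omega_{R/\kappa}<\infty$. Then $R$ is a reduced complete intersection.*

**Proof.** Let $\mathfrak p$ be a minimal prime. We claim that $R_{\mathfrak p}$ is a field. In positive characteristic this is assumed. In characteristic zero, $\Omega_{R_{\mathfrak p}/\kappa}$ has finite projective dimension over an Artinian local ring, so it is free, and $R_{\mathfrak p}$ is regular by [Sta, Tag 04QN].

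As $\kappa$ is perfect, we get $\pi_1(L_{R/\kappa})_{\mathfrak p}=0$. Theorem 2.4 with $Z=\tau_{\ge1}L_{R/\kappa}$ shows that $R$ is a complete intersection. Being Cohen–Macaulay and generically reduced, it is reduced. □

## 3 A criterion for regularity and complete intersections

In this section, we define truncations of Frobenius–Witt cotangent complex and determine when they have finite flat dimension (Theorem 3.5 and Corollary 3.6).

Throughout, $\Lambda$ is $\mathbb Z$ or $\mathbb F_p$, and $R$ is a $p$-local Noetherian $\Lambda$-algebra. By (1.1), there is a map

$$FL_R\longrightarrow\psi^*L_{R/\Lambda}\tag{3.1}$$

whose fiber is $\overline R$ if $\Lambda=\mathbb Z$, and zero if $\Lambda=\mathbb F_p$. We first recall a standard fact.

**Lemma 3.1.** *Let $S$ be a Noetherian lci $\Lambda$-algebra. Then $L_{S/\Lambda}$ has flat dimension $\le1$. If $S$ is moreover reduced and flat over $\Lambda$, then $L_{S/\Lambda}\simeq\Omega_{S/\Lambda}$.*

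**Proof.** Since $\Lambda$ is regular, the map $\Lambda\to S$ is lci in the sense of [Avr99], and the first assertion is [Avr99, Thm 1.2]. It implies that $\pi_1L_{S/\Lambda}$ embeds in a flat module. Under the further hypotheses, the local rings of $S$ at its minimal primes are fields separable over $\operatorname{Frac}\Lambda$. So this submodule vanishes at every associated prime of $S$, and is zero. □

**Definition 3.2.** *Let $Z\to L_{R/\Lambda}$ be a map in $D(R)$ such that $Z$ is 1-connective and $\pi_1Z$ vanishes at the minimal primes of $R$. Suppose given a lift of $\psi^*Z\to\psi^*L_{R/\Lambda}$ along (3.1). We call*

$$\mathcal T:=\operatorname{cofib}(\psi^*Z\to FL_R)$$

*a* truncation *of $FL_R$.*

For $\Lambda=\mathbb Z$, such a lift is a factorization of $\partial_R$ through $\psi^*X$, where $X:=\operatorname{cofib}(Z\to L_{R/\mathbb Z})$. Then $\mathcal T=\operatorname{fib}(\psi^*X\to\overline R[1])$ is Mao's formula with $X$ in place of the cotangent complex.

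**Example 3.3.** Taking $Z=0$ gives $FL_R$. For $n\ge2$ one may always take $Z=\tau_{>n}L_{R/\mathbb Z}$, since $\overline R[1]$ lies in degrees $\le2$.

**Construction 3.4.** In two cases we may take $Z=\tau_{\ge1}L_{R/\Lambda}$. We denote the resulting truncation by $F\Omega_R^{\mathbb L}$.

- Let $R$ be a reduced $\mathbb F_p$-algebra, and $\Lambda=\mathbb F_p$. The condition on $\pi_1Z$ holds by Lemma 3.1, and (3.1) is an equivalence. We get $F\Omega_R^{\mathbb L}=\psi^*\Omega_{R/\mathbb F_p}$.
- Let $R$ be normal and $p$-torsion-free, and $\Lambda=\mathbb Z$. Then $R$ is flat over $\mathbb Z_{(p)}$. By Lemma 3.1, the module $\pi_1Z$ vanishes at all primes of height $\le1$, and these include the associated primes of $\overline R=R/p$. Hence the mapping anima
$$\operatorname{Map}_{\overline R}(\psi^*Z,\overline R[1])\simeq\operatorname{Hom}_R(\pi_1Z,\psi_{R*}\overline R)$$
is contractible. So $\partial_R$ factors uniquely through $\psi^*\Omega_{R/\mathbb Z}$, and $F\Omega_R^{\mathbb L}=\operatorname{fib}(\psi^*\Omega_{R/\mathbb Z}\to\overline R[1])$.

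**Theorem 3.5.** *Let $\mathcal T$ be a truncation of $FL_R$.*

- *If $\mathcal T$ has finite flat dimension, then $R$ is lci.*
- *If $\mathcal T$ is flat, then $R$ is regular.*

**Proof.** Both conclusions can be checked at maximal ideals, and these contain $p$. We may thus assume that $R$ is local, with residue field $k$ of char $p$. Let $\varphi$ denote the Frobenius of $k$, so that $\psi^*M\otimes^{\mathbb L}_{\overline R}k\simeq\varphi^*(M\otimes^{\mathbb L}_Rk)$ for $M\in D(R)$.

Put $X:=\operatorname{cofib}(Z\to L_{R/\Lambda})$. The map $\mathcal T\to\psi^*X$ has fiber $\overline R$ or $0$. If $\mathcal T$ has finite flat dimension, it follows that $\varphi^*(X\otimes^{\mathbb L}k)$ is bounded, and hence so is $X\otimes^{\mathbb L}k$. By Theorem 2.4, the ring $R$ is a complete intersection.

Now suppose that $\mathcal T$ is flat, and write $\widehat R=Q/I$ as in Theorem 2.4. By (1.1), we have $FL_R\otimes^{\mathbb L}k\simeq FL_{\widehat R}\otimes^{\mathbb L}k$. Consider the maps

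$$\varphi^*\pi_1(Z\otimes^{\mathbb L}k)\longrightarrow\pi_1(FL_R\otimes^{\mathbb L}k)\longrightarrow\varphi^*\pi_1(L_{\widehat R/Q}\otimes^{\mathbb L}k).$$

The first is surjective because $\mathcal T$ is flat. The second is injective by (1.1) for $Q\to\widehat R$, because $FL_Q$ is flat. The composite vanishes by Theorem 2.4. So the middle term is zero.

By Lemma 3.1 and (3.1), the complex $FL_R\otimes^{\mathbb L}k$ is therefore concentrated in degree 0. Now (1.1) for $R\to k$, together with flatness of $FL_k$, shows that $L_{k/R}$ lies in degrees $\le1$. Thus $R$ is regular [Iye07, Prop 8.12]. □

**Corollary 3.6.** *Let $\mathcal T$ be $FL_R$, or $F\Omega_R^{\mathbb L}$ in the cases of Construction 3.4. Then $\mathcal T$ is flat if and only if $R$ is regular. It has finite flat dimension if and only if $R$ is lci, and in that case $\mathcal T\simeq FL_R$ has flat dimension $\le1$.*

**Proof.** If $R$ is lci, then Lemma 3.1 and (3.1) show that $\mathcal T\simeq FL_R$ has flat dimension $\le1$. If $R$ is regular, this complex is flat by Mao's theorem. The converses are Theorem 3.5. □

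The base change along $\psi_R$ has to be derived, even for normal rings.

**Example 3.7.** Let $R$ be the $p$-th Veronese subring of $\mathbb Z[x,y,z]$, localized at the ideal generated by $p$ and the elements of positive degree. It is a normal $p$-torsion-free $\delta$-ring. By [Mao26, Cor 3.10],

$$F\Omega_R\cong\overline R\oplus\big(\Omega_{\overline R/\mathbb F_p}\otimes_{\overline R,\mathrm{Frob}}\overline R\big),$$

where the tensor product is underived. Let $S:=\mathbb F_p[x,y,z]_{(x,y,z)}$. The Frobenius of $\overline R$ factors as $\overline R\subseteq S\cong S^p\subseteq\overline R$, and $\overline R$ is free over $S^p$ on a set of monomials. Since $S$ is regular, $F\Omega_R$ has projective dimension $\le3$ over $\overline R$.

On the other hand, $\overline R$ has multiplicity $p^2$ and embedding codimension $c=\binom{p+2}2-3$. A complete intersection would have multiplicity at least $2^c>p^2$. So $R$ is not lci. The ring $\overline R$ is a similar example in char $p$.

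**Remark 3.8.** The generic condition in Definition 3.2 is needed as well. The ring $\mathbb F_p[x,y]/(x^{2p},x^py^p,y^{2p})$ has free Kähler differentials, and is not a complete intersection.

## 4 Coherent rings of weak dimension two

In this section, which does not use the previous two, we prove Theorem 1.4. The main step is to compute the associated graded ring of $R\otimes_{R^p}R$ along the diagonal (Proposition 4.3). Tensor products are underived unless marked.

Until Proposition 4.3, let $R$ be a local coherent domain of char $p$ and weak global dimension $\le2$, with fraction field $K$ such that $[K:K^p]<\infty$. Let $\Sigma$ be the set of primes $\mathfrak q$ for which $R_{\mathfrak q}$ is a valuation ring. For a torsion-free module $M$, put

$$M^\#:=\bigcap_{\mathfrak q\in\Sigma}M_{\mathfrak q}\subseteq M_K.$$

Note that $(M^\#)_{\mathfrak q}=M_{\mathfrak q}$ for $\mathfrak q\in\Sigma$. The next lemma is a form of the familiar freeness of reflexive modules in dimension two.

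**Lemma 4.1.** *The module $M^\#$ is flat. If $M$ is flat, then $M^\#=M$.*

**Proof.** The kernel of a map of finite free modules is finitely presented and flat, hence free. So duals of finitely presented modules are free. Also each $aR\cap bR$ is principal, i.e. $R$ is a GCD domain.

Let $N\subseteq M^\#$ be finitely generated. It is finitely presented by coherence, so $N^{**}\subseteq M_K$ is free. For $\mathfrak q\in\Sigma$, the module $N_{\mathfrak q}$ is free, so $N^{**}\subseteq N_{\mathfrak q}\subseteq M_{\mathfrak q}$. Thus $M^\#$ is a directed union of free modules.

Now let $M$ be flat and $m\in M^\#$. The ideal $\mathfrak c:=\{c\in R:cm\in M\}$ lies in no prime of $\Sigma$. Let $\mathfrak d\supseteq\mathfrak c$ be the directed union of the principal ideals generated by gcds of finite subsets of $\mathfrak c$.

Suppose that $\mathfrak d\ne R$, and let $\mathfrak q$ be minimal over $\mathfrak d$. As $\mathfrak q\notin\Sigma$, the GCD domain $R_{\mathfrak q}$ contains coprime nonunits $x,y$. For large $n$, the coprime elements $x^n,y^n$ lie in $\mathfrak dR_{\mathfrak q}$, hence in a proper principal ideal. This is absurd.

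So there are nonzero $c_1,\dots,c_r\in\mathfrak c$ with gcd 1. Then $R=\bigcap c_i^{-1}R$, and flatness gives $M=\bigcap c_i^{-1}M$, which contains $m$. □

In particular $R=R^\#$. Hence $R^{1/p}=(R^{1/p})^\#$, and the Frobenius of $R$ is flat. Put

$$A:=R\otimes_{R^p}R,\qquad J:=\ker(A\to R),\qquad E:=\operatorname{im}(\Omega_{R/\mathbb F_p}\to\Omega_{K/\mathbb F_p})^\#.$$

We view $A$ as an $R$-algebra through the left factor. Both $A$ and $E$ are flat over $R$.

For a flat module $M$, let $T(M)=\bigoplus_nT^n(M)$ be the quotient of $\operatorname{Sym}(M)$ by the $p$-th powers of elements of $M$. A $p$-basis of $K$ identifies $A_K$ with $K[y_1,\dots,y_d]/(y_1^p,\dots,y_d^p)$. Thus $J_K$ is nilpotent, and $J_K^n/J_K^{n+1}=T^n(E_K)$.

Summation over all permutations defines a map $T^n(M)\to M^{\otimes n}$. For free $M$, it sends the monomial basis to unit multiples of distinct orbit sums. By Lazard's theorem, it is therefore injective with flat cokernel for all flat $M$. We treat it as an inclusion.

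**Construction 4.2.** We use an algebraic form of Ehresmann's non-holonomic jets. Let $P:=R\oplus E$ be the trivial square-zero extension, with left $R$-algebra structure $a\mapsto(a,0)$ and right structure $a\mapsto(a,da)$. Set

$$P_n:=P\otimes_RP\otimes_R\cdots\otimes_RP\qquad(n\text{ factors}),$$

an $R$-algebra through the leftmost structure. All terms of $0\to E\to P\to R\to0$ are flat on both sides. So $P_n$ has a finite filtration whose graded pieces are tensor powers of $E$, and whose smallest step is $E^{\otimes n}$. In particular, $P_n$ and $P_n/E^{\otimes n}$ are flat.

The leftmost and rightmost structures agree on $R^p$, so they define a map $\tau_n:A\to P_n$ of $R$-algebras. If $\varepsilon_i:E\to P_n$ comes from the $i$-th factor, then

$$\tau_n(1\otimes a-a\otimes1)=\sum_{i=1}^n\varepsilon_i(da).$$

As $\varepsilon_i(E)^2=0$, the map $\tau_n$ kills $J^{n+1}$. Over $K$, it induces the inclusion $J_K^n/J_K^{n+1}=T^n(E_K)\subseteq E_K^{\otimes n}$.

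**Proposition 4.3.** *The ideal $J$ is nilpotent, and $\operatorname{gr}_JA\cong T(E)$.*

**Proof.** We first show that $J\to E$ is surjective. By the definition of $E$, this holds after localizing at any $\mathfrak q\in\Sigma$. Hence $J_{\mathfrak q}^n$ maps onto $T^n(E_{\mathfrak q})$ for such $\mathfrak q$.

Let $\omega\in E$. For each $n\ge2$, we construct a lift $z_n\in J_K$ of $\omega$ such that

$$z_n\in A_{\mathfrak q}+J_K^n\quad\text{for every }\mathfrak q\in\Sigma.\tag{4.1}$$

For $n=2$, any lift will do. Given $z_n$, write $z_n=a_{\mathfrak q}+j_{\mathfrak q}$ as in (4.1). Lemma 4.1, applied to $P_n/E^{\otimes n}$, shows that

$$\tau_n(z_n)=y+t\quad\text{with }y\in P_n,\ t\in E_K^{\otimes n}.$$

For each $\mathfrak q\in\Sigma$, we then have

$$t-\tau_n(j_{\mathfrak q})=\tau_n(a_{\mathfrak q})-y\in(P_n)_{\mathfrak q}\cap E_K^{\otimes n}=E_{\mathfrak q}^{\otimes n}.$$

Applying Lemma 4.1 again, now to $E^{\otimes n}/T^n(E)$, we find $j\in J_K^n$ with $t-\tau_n(j)\in E^{\otimes n}$. It follows that

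$$\tau_n(j_{\mathfrak q}-j)\in E_{\mathfrak q}^{\otimes n}\cap T^n(E_K)=T^n(E_{\mathfrak q}).$$

So $j_{\mathfrak q}-j\in J_{\mathfrak q}^n+J_K^{n+1}$, and we may take $z_{n+1}:=z_n-j$.

For large $n$ we have $J_K^n=0$. Then (4.1) says that $z_n\in A^\#=A$, so $z_n\in J$. This proves surjectivity.

Now put $F^n:=A\cap J_K^n$. The map $\tau_n$ embeds $F^n/F^{n+1}$ into $P_n\cap T^n(E_K)=T^n(E)$. By the surjectivity just proved, $J^n\subseteq F^n$ maps onto $T^n(E)$. Hence $F^n/F^{n+1}=T^n(E)$ and $F^n=J^n+F^{n+1}$. Since $F^n=0$ for large $n$, we conclude that $F^n=J^n$ for all $n$. □

To pass from $\operatorname{gr}_JA$ to $A$, we use a theorem of Rodicio, which has no Noetherian hypothesis.

**Proposition 4.4. ([Rod95])** *Let $B$ be a ring, $\mathfrak b$ an ideal, and $H_*$ the homology of the Koszul complex on an arbitrary set of generators of $\mathfrak b$. Then $L_{(B/\mathfrak b)/B}$ has flat dimension $\le2$ if and only if $H_1$ is flat over $B/\mathfrak b$ and the map $\bigwedge^*H_1\to H_*$ is an isomorphism.*

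**Theorem 4.5.** *Let $R$ be a coherent domain of char $p$ and weak global dimension $\le2$, whose fraction field $K$ satisfies $[K:K^p]<\infty$. Then $L_{R/\mathbb F_p}$ and $FL_R$ are flat.*

**Proof.** We may assume that $R$ is local. Choose a surjection $G\to J$ from a free $R$-module, and form the Koszul complex $C:=A\otimes_R\bigwedge^*G$. Filter it by

$$\operatorname{Fil}^wC_i:=J^{w-i}\otimes_R\textstyle\bigwedge^iG.$$

This filtration is multiplicative and finite in each degree. By Proposition 4.3, its associated graded is the Koszul complex of $T(E)$ on a set of generators of the augmentation ideal.

By Lazard's theorem, $T(E)$ is a filtered colimit of augmented algebras $R[y_1,\dots,y_m]/(y_1^p,\dots,y_m^p)$. Hence $L_{R/T(E)}$ has flat dimension $\le2$. By Proposition 4.4, $H_*(\operatorname{gr}C)$ is the exterior algebra on the flat module $H_1(\operatorname{gr}C)$.

The differentials in the spectral sequence of $C$ raise the weight, and $H_0=R$ has weight 0. So they vanish on $H_1$, and by multiplicativity they all vanish. Thus $H_1(C)$ has a finite filtration with flat graded pieces, and $\bigwedge^*H_1(C)\to H_*(C)$ is an isomorphism on associated gradeds, hence an isomorphism. By Proposition 4.4 again, $L_{R/A}$ has flat dimension $\le2$.

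Transitivity and flat base change give $L_{R/A}\simeq L_{R/R^p}[1]$. The Frobenius $\varphi$ of $R$ induces the zero map on the cotangent complex [GR03, Lem 6.5.13(i)]. As in [Mao26, Cons A.9], this yields

$$L_{R/R^p}\simeq L_{R/\mathbb F_p}\oplus\varphi^*L_{R/\mathbb F_p}[1].$$

Therefore $\varphi^*L_{R/\mathbb F_p}$ is flat. Since $\varphi$ is faithfully flat, $L_{R/\mathbb F_p}$ is flat, and so is $FL_R\simeq\psi^*L_{R/\mathbb F_p}$. □

**Corollary 4.6.** *Let $S$ be a ring, and $\varpi\in S$ a nonzerodivisor which is nilpotent modulo $p$. If $R:=S/\varpi$ is as in Theorem 4.5, then $FL_S$ is flat.*

**Proof.** Base change (1.1), for $S\to R$, along the multiplication map $\overline R\to R$. We get a fiber sequence

$$FL_S\otimes^{\mathbb L}_{\overline S}R\longrightarrow\varphi^*L_{R/\mathbb F_p}\longrightarrow R[1],$$

whose first term is thus flat. Since $\pi_0\overline S\to R$ is surjective with nilpotent kernel, the connective module $FL_S$ is flat. □

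**Remark 4.7.** A valuation ring of char $p$ is the directed union of its intersections with finitely generated subfields of its fraction field. So Theorem 4.5 recovers the flatness of its cotangent complex [GR03], and the char $p$ case of [Mao26, Thm 1.6], without any ramification theory.

We end with two examples. Let $V:=\mathbb F_p[t^{1/p^\infty}]$, and let $\mathfrak n\subseteq V$ be generated by all $t^{1/p^n}$. For an inclusion $B\subseteq B'$ of domains of char $p$, put

$$W:=B'\otimes_{\mathbb F_p}V,\qquad\mathfrak a:=\mathfrak nW,\qquad R:=B\oplus\mathfrak a\subseteq W.$$

The ideal $\mathfrak a=\bigcup_nt^{1/p^n}R$ is idempotent and flat over both $R$ and $W$, and $R/\mathfrak a=B$. Note that $dt=0$ in $\Omega_{R/\mathbb F_p}$.

**Example 4.8. (Weak dimension two does not suffice)** Take $B'=\mathbb F_p(y)$ and $B=\mathbb F_p(u)$, with $u=y^p$. Then $\operatorname{Frac}R$ has finite $p$-degree, and $R$ has weak global dimension $\le2$, as for the pseudo-valuation domains of [Dob78]. Indeed, for $R$-modules $M$ and $N$, the complex $M\otimes^{\mathbb L}_RN$ is an extension of

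$$(B\otimes^{\mathbb L}_RM)\otimes_B(B\otimes^{\mathbb L}_RN)\qquad\text{by}\qquad(\mathfrak a\otimes_RM)\otimes^{\mathbb L}_W(\mathfrak a\otimes_RN).$$

The former lies in degrees $\le2$. The latter lies in degrees $\le1$, because $W$ is a Prüfer domain.

We have $t\,du=d\big((t^{1/p}y)^p\big)=0$. So the image of $du$ in $\pi_0FL_R=\Omega_{R/\mathbb F_p}\otimes_{R,\varphi}R$ is killed by $t^p$. It is nonzero, since it remains so in $\Omega_{B/\mathbb F_p}\otimes_{B,\varphi}B$. Thus $FL_R$ is not flat.

**Example 4.9. (Flat Frobenius does not suffice)** Take $B'=\mathbb F_p[y,z]$ and $B=\mathbb F_p[u]$, with $u=yz$. Then $R$ is spanned by the monomials $t^ry^iz^j$ with $r>0$ or $i=j$. Decompose $R$ according to the residues $0\le a,b<p$ of $(i,j)$ modulo $p$. The summand is $u^aR^p$ if $a=b$, and $y^az^b\bigcup_nt^{1/p^n}R^p$ otherwise. Hence the Frobenius of $R$ is flat.

Consider the map $R\to V$ given by $y,z\mapsto0$. In $\Omega_{R/\mathbb F_p}\otimes_RV$ we have $t^2du=d(ty\cdot tz)=0$. But $du\ne0$ there, since it generates the quotient $\Omega_{B/\mathbb F_p}\otimes_BB/(u)$. As $V$ is perfect, $\pi_0(FL_R)\otimes_RV$ also has torsion, so $FL_R$ is not flat.

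Thus Kunz's criterion and Mao's criterion, which agree for Noetherian $\mathbb F_p$-algebras, differ already in transcendence degree three. An example in the opposite direction, with flat cotangent complex and non-flat Frobenius, is given in [CSA26].

## Bibliography

- [AFH94] L. Avramov, H.-B. Foxby, B. Herzog. Structure of local homomorphisms. *J. Algebra* 164 (1994).
- [AH94] L. Avramov, J. Herzog. Jacobian criteria for complete intersections. The graded case. *Invent. Math.* 117 (1994).
- [Avr99] L. Avramov. Locally complete intersection homomorphisms and a conjecture of Quillen on the vanishing of cotangent homology. *Ann. of Math.* 150 (1999).
- [BGP24] B. Briggs, E. Grifo, J. Pollitz. Bounds on cohomological support varieties. *Trans. Amer. Math. Soc. Ser. B* 11 (2024).
- [BH93] W. Bruns, J. Herzog. *Cohen–Macaulay rings*. Cambridge University Press, 1993.
- [BI23] B. Briggs, S. Iyengar. Rigidity properties of the cotangent complex. *J. Amer. Math. Soc.* 36 (2023).
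- [Bri22] B. Briggs. Vasconcelos' conjecture on the conormal module. *Invent. Math.* 227 (2022).
- [CSA26] *A Cartier smooth algebra with non-flat Frobenius*. arXiv:2612.36809.
- [Dob78] D. Dobbs. On the weak global dimension of pseudovaluation domains. *Canad. Math. Bull.* 21 (1978).
- [Fer67] D. Ferrand. Suite régulière et intersection complète. *C. R. Acad. Sci. Paris* 264 (1967).
- [GR03] O. Gabber, L. Ramero. *Almost ring theory*. Lecture Notes in Math. 1800, 2003.
- [HJ24] M. Hochster, J. Jeffries. A Jacobian criterion for nonsingularity in mixed characteristic. *Amer. J. Math.* 146 (2024).
- [Ill71] L. Illusie. *Complexe cotangent et déformations I*. Lecture Notes in Math. 239, 1971.
- [IS26] R. Ishizuka, K. Shimada. The Nygaard graded piece, the Frobenius–Witt cotangent complex and regularity criteria. arXiv:2611.22214.
- [Iye07] S. Iyengar. André–Quillen homology of commutative algebras. *Contemp. Math.* 436 (2007).
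- [Lyu26] S. Lyu. Regular rings over valuation rings. arXiv:2603.29104.
- [Mao26] Z. Mao. Frobenius–Witt cotangent complex for derived rings. arXiv:2608.04487.
- [Rod95] A. Rodicio. Flat exterior Tor algebras and cotangent complexes. *Comment. Math. Helv.* 70 (1995).
- [Sai22] T. Saito. Frobenius–Witt differentials and regularity. *Algebra Number Theory* 16 (2022).
- [Shi26] K. Shimada. Frobenius–Witt cotangent complexes. arXiv:2605.14803.
- [Sta] The Stacks project authors. *The Stacks project*.
- [Tak26] R. Takeuchi. A criterion for log regularity via log Frobenius–Witt differentials. arXiv:2604.17394.
- [Vas67] W. Vasconcelos. Ideals generated by R-sequences. *J. Algebra* 6 (1967).
- [Vas78] W. Vasconcelos. On the homology of $I/I^2$. *Comm. Algebra* 6 (1978).
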